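\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,enumerate}
\usepackage[margin=1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}{Definition}
\newtheorem{remark}{Remark}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bR}{\mathbb{R}}
\newcommand{\bC}{\mathbb{C}}
\newcommand{\ve}{\varepsilon}

\title{Exotic spheres as embedded minimal submanifolds of the round sphere}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that exotic spheres occur as embedded minimal submanifolds of round spheres. Every Kervaire sphere of dimension $m\geq 9$ has infinitely many non-congruent minimal embeddings into $\bS^{m+4}$. The embeddings are built by shooting profile curves from the focal submanifolds of two isoparametric foliations and joining them in a singular limit. We also show that in the classical codimension two representation, every equivariant minimal immersion of these spheres has self-intersections.
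\end{abstract}

\maketitle

\section{Introduction}

We construct closed embedded minimal submanifolds of the round sphere that are homeomorphic, but not diffeomorphic, to a sphere. They have codimension four, and the first one is an exotic $9$-sphere in $\bS^{13}$.

A basic problem in the program of Hsiang--Lawson~\cite{HL} is to decide which smooth manifolds are realized as minimal submanifolds of round spheres. For the standard sphere, non-equatorial minimal embeddings of codimension one were found by Hsiang, Hsiang--Sterling and Tomter~\cite{Hs,HS,To}, and the remaining dimensions were recently settled in~\cite{QWZ}. Many products and non-trivial sphere bundles have been realized in~\cite{FT,LW,Zh}. None of these constructions can produce an exotic sphere, since a homotopy sphere of dimension at least five that embeds as a hypersurface of a sphere is standard by the $h$-cobordism theorem.

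In 1985, Hsiang--Hsiang--Sterling~\cite{HHS} constructed minimal \emph{immersions} of Kervaire spheres in codimension two. This leaves the question of whether an exotic sphere can be minimally \emph{embedded} in a round sphere. We know of no earlier example, in any codimension.

\begin{theorem}\label{thm:main}
For every $m\geq 9$ with $m\equiv 1\pmod 4$, the Kervaire sphere of dimension $m$ has a sequence of minimal embeddings into the unit sphere $\bS^{m+4}$ whose volumes tend to infinity.
\end{theorem}

These spheres are exotic whenever $m\notin\{13,29,61,125\}$, by~\cite{Bro,HHR}. By Straume's classification~\cite{St}, they are the only exotic spheres with an action of cohomogeneity one.

Theorem~\ref{thm:main} follows from a result on Brieskorn manifolds. For $Z\in\bC^n$ write $Z\cdot Z=\sum Z_j^2$, and for odd $d\geq3$ let
\[
\Sigma_d:=\{(Z,\zeta)\in\bC^n\oplus\bC:\ Z\cdot Z=\zeta^d,\ |Z|^2+|\zeta|^2=1\},\qquad m:=\dim\Sigma_d=2n-1.
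\]
The group $G:=\bS^1\times \mathrm O(n)$ acts on $\Sigma_d$ by $(\lambda,A)(Z,\zeta)=(\lambda^dAZ,\lambda^2\zeta)$. Brieskorn~\cite{Br} proved that $\Sigma_d$ is the Kervaire sphere when $n$ is odd and $d\equiv\pm3\pmod 8$. Given an integer $k\geq2$, we let $G$ act on $\bS^{m+4}\subset\bC^n\oplus\bC\oplus\bC$ by
\begin{equation}\label{eqn:action}
(\lambda,A)(Z,\zeta_1,\zeta_2)=(\lambda^dAZ,\lambda^2\zeta_1,\lambda^{2k}\zeta_2).
\end{equation}

\begin{theorem}\label{thm:brieskorn}
Let $n\geq4$ and $k\geq k_0(n)$. For every odd $d\geq d_0(n,k)$ coprime to $k$, there is a $G$-equivariant minimal embedding $\Sigma_d\hookrightarrow\bS^{m+4}$. Its volume is at least $cd$, where $c>0$ is independent of $d$.
\end{theorem}

Taking $n$ odd, $k$ a large power of two, and $d\equiv3\pmod8$ gives Theorem~\ref{thm:main}. The last summand in~\eqref{eqn:action} cannot be removed, or replaced by a trivial representation.

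\begin{theorem}\label{thm:obstruction}
Let $n\geq4$, let $d\geq3$ be odd, and let $G$ act on $\bC^n\oplus\bC\oplus\bR^l$, $l\geq0$, by $(Z,\zeta,u)\mapsto(\lambda^dAZ,\lambda^2\zeta,u)$. No equivariant minimal immersion of $\Sigma_d$ into the unit sphere of this space is injective.
\end{theorem}

We use the method of Firester--Tsiamis~\cite{FT}. They shoot profile curves from a focal submanifold of an isoparametric foliation, control the shots through the limits of small and large initial height, close them up by reflection, and read off the topology from the normal disk bundles. Our profiles lie in $\bS^3$ and have two height functions $z=(z_1,z_2)$. In the limits $d\to\infty$ and $k\to\infty$, their equation degenerates to the hypersurface equation of~\cite{FT} for $g=4$ and $g=2$ principal curvatures, respectively.

Self-intersections arise where $z=0$. On the $g=4$ part of the profile, $z_1$ and $z_2$ are almost proportional and both change sign. We separate their zeros by showing that their Wronskian does not vanish. For the profile to close up, however, this Wronskian has to be almost zero where the $g=4$ part begins. We arrange this by first sending the profile once along the generating arc of a Clifford hypersurface.

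\begin{remark}
The profile in Proposition~\ref{prop:outer} generates a minimal hypersphere of $\bS^{2n}$ of the kind found in~\cite{Hs,HS,To}. Its existence is not new, but we give a proof because we need its intersection index. That proof follows Hsiang's shooting method, with a winding count like those used for Einstein metrics in~\cite{Bo,NW}. Lemma~\ref{lemma:leave} is an instance of Fenichel's unstable fibration~\cite{Fe}, which we prove directly. Our results do not cover Milnor's $7$-spheres, and they do not exclude less symmetric embeddings in codimension two or three.
\end{remark}

\section{Preliminaries}

Throughout, $n\geq4$, $m=2n-1$, $N:=2n-3$, and $d$ is odd.

\subsection{The isoparametric foliation}
The level sets of $|Z\cdot Z|$ form an isoparametric foliation of $\bS^m\subset\bC^n$ with $(g,m_1,m_2)=(4,1,n-2)$. Its focal submanifolds are
\[
M_1=\{\xi\in\bS^m:\xi\cdot\xi=0\},\qquad M_2=\{\lambda a:\lambda\in\bS^1,\ a\in\bS^{n-1}\subset\bR^n\}.
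\]
The first is the Stiefel manifold of orthonormal pairs $(a,b)$, through $\xi=(a+ib)/\sqrt2$. For $\xi\in M_1$, $e^{i\varphi}\in\bS^1$ and $x=(p,q,z_1,z_2)\in\bS^3$, define
\[
\Phi(\xi,\varphi,x):=\bigl(p\,\xi+q\,e^{id\varphi}\bar\xi,\ z_1e^{i\varphi},\ z_2e^{ik\varphi}\bigr)\in\bS^{m+4}.
\]
This map is equivariant for the transitive action $(\xi,e^{i\varphi})\mapsto(\lambda^dA\xi,\lambda^2e^{i\varphi})$ on $M_1\times\bS^1$. Its first component $Z$ satisfies
\begin{equation}\label{eqn:recover}
|Z|^2=p^2+q^2,\qquad Z\cdot Z=2pq\,e^{id\varphi},\qquad pZ-qe^{id\varphi}\bar Z=(p^2-q^2)\,\xi .
\end{equation}

\subsection{The profile equation}
Let $\ve:=k/d$ and
\[
U_\ve:=(p^2-q^2)^{2n-4}\Bigl[p^2q^2+\ve^2(p^2+q^2)\bigl(z_2^2+k^{-2}z_1^2\bigr)\Bigr].
\]
We also use this formula for arbitrary real $\ve\geq0$.

\begin{proposition}\label{prop:reduction}
A regular curve in $\bS^3\cap\{0<q<p\}$ generates under $\Phi$ an immersed $m$-dimensional submanifold of volume $c_nd\int\sqrt{U_\ve}\,ds$. The submanifold is minimal if and only if the curve is critical for this integral.
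\end{proposition}
\begin{proof}
We compute at $\xi_0=(e_1+ie_2)/\sqrt2$ and $\varphi=0$. A variation $v\in\bC^{n-2}$ of $\xi$ is mapped to $pv+q\bar v$, which contributes the factor $(p^2-q^2)^{n-2}$. In the basis $\xi_0,\bar\xi_0$ of $\bC^2$, the two remaining orbit directions are mapped to $i(p,-q,0,0)$ and $i(0,dq,z_1,kz_2)$. Their Gram determinant is $d^2p^2q^2+(p^2+q^2)(z_1^2+k^2z_2^2)$. All these vectors are orthogonal to the variations of $x$, which gives the volume formula.

The submanifold is invariant under $\mathrm O(n-2)$, and under complex conjugation composed with $e_2\mapsto-e_2$. These isometries fix the point under consideration, and their common fixed space is $\bR\xi_0\oplus\bR\bar\xi_0\oplus\bR^2$. The mean curvature vector lies in this space, so it vanishes if and only if the first variation vanishes for variations of the curve.
\end{proof}

Let $U=w^2$ be a non-negative homogeneous polynomial of degree $2(m-1)$, and let $D$ be the Euclidean gradient. On the unit sphere, the critical curves of $\int w\,ds$ in $\{w>0\}$ solve
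\begin{equation}\label{eqn:arc}
(wx')'=Dw-mwx,
\end{equation}
where primes denote derivatives in spherical arclength $s$. In the time $t$ defined by $ds=w\,dt$, they are the non-constant solutions of
\begin{equation}\label{eqn:star}\tag{$\star$}
\ddot x=\tfrac12DU-\bigl((m-1)U+|\dot x|^2\bigr)x
\end{equation}
for which the conserved energy $|\dot x|^2-U$ is zero. We call them \emph{trajectories} of $U$. They exist for all $t$. They never meet $\{U=0\}$ in finite time, because this set consists of equilibria.

The sphere $\{q=0\}$ is invariant, and on it $U_\ve=\ve^2V_k$, where
\[
V_k:=p^{2N}\bigl(z_2^2+k^{-2}z_1^2\bigr).
\]
The potential $U_0$ is invariant under rotations of $z$. Its restriction to $\{z_2=0\}$ gives the hypersurface equation of~\cite{FT} for $(g,m_1,m_2)=(4,1,n-2)$, while $V_\infty=p^{2N}z_2^2$ gives that equation for $(2,1,N)$. Along any solution of~\eqref{eqn:star} for $U_\ve$, the Wronskian $J:=z_1\dot z_2-z_2\dot z_1$ satisfies
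\begin{equation}\label{eqn:J}
\dot J=\ve^2(1-k^{-2})(p^2-q^2)^{2n-4}(p^2+q^2)\,z_1z_2.
\end{equation}

\subsection{Singular initial data}
We use the Briot--Bouquet theorem in the following form. Suppose that $F$ is analytic, $F(0,v_0)=0$, and no eigenvalue of $D_vF(0,v_0)$ is a positive integer. Then $X\frac{dv}{dX}=F(X,v)$ has a unique analytic solution with $v(0)=v_0$, and this solution depends analytically on parameters.

We call $a$ a \emph{wall point} if, in orthonormal linear coordinates $x=(y,u)$ with $y(a)=0$, we have $w=y^\nu b$ near $a$ on the side $y>0$. Here $\nu\geq1$, and $b$ is positive, analytic and even in $y$. Near such a point, \eqref{eqn:arc} gives $yy''=\nu(1-y'^2)+O(y)$. Hence, for small $y$,
\begin{equation}\label{eqn:convex}
(y^2)''\geq1.
\end{equation}

\begin{lemma}\label{lemma:wall}
Let $a$ be a wall point.
\begin{enumerate}[(i)]
\item There is a unique solution of~\eqref{eqn:arc} in $\{y>0\}$ with $x(s)\to a$ as $s\downarrow0$, called the \emph{shot} from $a$. Near $a$, its coordinates $u$ are analytic functions of $y^2$, of $a$, and of any analytic parameters in $b$.
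\item If $x_j:[0,s_0]\to\{y>0\}$ solve~\eqref{eqn:arc} and $x_j(0)\to a$, then $x_j$ converges to the shot from $a$, uniformly for small $s\geq0$ and smoothly for small $s>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $u=\sqrt{1-y^2}\,\omega$, with $\omega$ in an analytic chart of the wall. For graphs $\omega(y)$, the functional is $\int y^\nu L(y^2,\omega,\omega_y)\,dy$, where $L$ is even and strictly convex in $\omega_y$. Put $X=y^2$ and $P=y^{-1}\partial L/\partial\omega_y$. Then $\omega_X$ is an analytic function of $(X,\omega,P)$, and the Euler--Lagrange equation reads
\[
2XP_X=-(\nu+1)P+\partial_\omega L .
\]
The last term is independent of $P$ at $X=0$. This is a Briot--Bouquet system for $(\omega,P)$ with eigenvalues $0$ and $-\frac{\nu+1}2$, which gives existence and analyticity.

For uniqueness, \eqref{eqn:arc} gives $(wu')'=wA(x)$ with $A$ analytic. Along any solution issuing from $a$, the function $y$ increases by~\eqref{eqn:convex}, and $wu'\to0$ at $a$. Thus $u'=w^{-1}\int_0^swA=O(s)$, and $y$ is a regular parameter. With $\Lambda=\sqrt{1+|u_y|^2}$, we obtain
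\[
\frac{u_y}{\Lambda}=\frac1{b(y,u(y))}\int_0^y\Bigl(\frac\sigma y\Bigr)^{\nu}(bA\Lambda)(\sigma)\,d\sigma .
\]
Two solutions therefore satisfy $\sup_{(0,y]}|u_y-\tilde u_y|\leq Cy\sup_{(0,y]}|u_y-\tilde u_y|$, so they coincide.

In (ii), inequality~\eqref{eqn:convex} shows that every subsequential uniform limit has $y^2\geq s^2/2$ for small $s$. The convergence is then smooth for $s>0$, and the limit is the shot by (i).
\end{proof}

The other singular point that we need is $o:=(1,0,0,0)$, whose orbit is $M_1$.

\begin{lemma}\label{lemma:pole}
Let $\ve=k/d$ and $\varrho=e^{t/d}$. The solutions of~\eqref{eqn:star} for $U_\ve$ that tend to the equilibrium $o$ as $t\to-\infty$ have the form
\begin{equation}\label{eqn:pole}
z_1=\varrho\,u_1(\varrho^2),\qquad z_2=\varrho^ku_2(\varrho^2),\qquad q=\varrho^du_3(\varrho^2),
\end{equation}
with $u$ analytic near $0$. There is exactly one for each $u(0)\in\bR^3$, and it depends analytically on $u(0)$.
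\end{lemma}
\begin{proof}
Let $(y_1,y_2,y_3)=(z_1,z_2,q)$ and $(k_1,k_2,k_3)=(1,k,d)$. Equation~\eqref{eqn:star} reads $(\varrho\partial_\varrho)^2y_j=(k_j^2+B_j)y_j$, where $B_j$ is an analytic function of the quantities $y_i^2,y_i\dot y_i,\dot y_i^2$ that vanishes at zero. Substituting~\eqref{eqn:pole}, with $X=\varrho^2$ and $v=u_X$, gives
\[
Xu_X=Xv,\qquad X(v_j)_X=-(k_j+1)v_j+G_j(X,u,Xv)\,u_j
\]
with $G_j$ analytic. The Briot--Bouquet theorem gives one solution for each $u(0)$.

The equilibrium $o$ is hyperbolic, with a three-dimensional unstable manifold. The map sending a small $u(0)$ to the state at a fixed small $\varrho$ takes values in the local unstable manifold and has injective differential at $0$. Its image is thus a neighborhood of $o$ in that manifold. The form~\eqref{eqn:pole} is preserved by time translation, so it holds on the whole unstable manifold.
\end{proof}

\section{Topology of the minimal submanifolds}

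We now determine which profiles generate embeddings of $\Sigma_d$.

\begin{definition}
A regular open arc in $\bS^3\cap\{0<q<p\}$ is \emph{admissible} if its two ends have the following form.
\begin{enumerate}[(a)]
\item At the first end, \eqref{eqn:pole} holds for a parameter $\varrho\downarrow0$, with $u$ smooth and $u_1(0)\neq0$.
\item At the second end, $y:=(p-q)/\sqrt2\downarrow0$ is a parameter. The coordinates $y_+:=(p+q)/\sqrt2$ and $z$ are smooth functions of $y^2$, and $y_+>0$ at $y=0$.
\end{enumerate}
\end{definition}

\begin{proposition}\label{prop:topology}
The closure of an admissible arc generates a smooth equivariant immersion of $\Sigma_d$. This immersion is an embedding if $\gcd(k,d)=1$, the closed arc is simple, and $z$ vanishes on it only at $o$.
\end{proposition}
\begin{proof}
Near the first end, put $\zeta=\varrho e^{i\varphi}$. Then
\[
\Phi=\bigl(p\,\xi+u_3\zeta^d\bar\xi,\ u_1\zeta,\ u_2\zeta^k\bigr),
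\]
where $p$ and the $u_j$ are smooth functions of $|\zeta|^2$. Since $u_1(0)\neq0$, this is an immersion of the product of $M_1$ with a disk.

Near the second end, write $e^{i\varphi}=\lambda^2$, $\xi=\lambda^d(a+ib)/\sqrt2$ and $v=yb$. Then
\[
\Phi=\bigl(\lambda^d(y_+a+iv),\ z_1\lambda^2,\ z_2\lambda^{2k}\bigr),
\]
where $y_+$ and $z$ are smooth functions of $|v|^2$. This is an immersion of the disk bundle over $M_2$ formed by the triples $(\lambda,a,v)$, with $v\perp a$ small, modulo $(\lambda,a,v)\sim(-\lambda,-a,-v)$.

These two charts compactify $M_1\times\bS^1\times(\text{arc})$ to a closed $G$-manifold. Any two admissible arcs are related by a diffeomorphism that preserves $\varrho$ near the first end and $y$ near the second, so this $G$-manifold does not depend on the arc. The arc $\{2pq=z_1^d,\ z_2=0\}$ is admissible, with $\varrho=z_1$, and it generates $\Sigma_d$ by~\eqref{eqn:recover}. It also satisfies the injectivity criterion below, which needs no condition on $k$ when $z_1\neq0$. The closed manifold is therefore $\Sigma_d$.

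Suppose that two points have the same image. If $Z\cdot Z=0$, both lie on $M_1\times\{0\}$, where the map is injective. Otherwise~\eqref{eqn:recover} shows that they have the same $p$ and $q$, and that $\omega=e^{i(\varphi-\tilde\varphi)}$ satisfies $\omega^d=1$. Moreover, $\tilde z_1=\omega z_1$ and $\tilde z_2=\omega^kz_2$. Since $z\neq0$, one of $\omega,\omega^k$ is real, and it equals $1$ because $d$ is odd. Thus $\omega=1$, and the two points lie over the same point of the arc. If $p>q$, then~\eqref{eqn:recover} determines $\xi$. If $p=q$, then $\lambda^2$ and $\lambda^da$ determine the class of $(\lambda,a,0)$. In both cases the points coincide.
\end{proof}

\section{Construction of the minimal embeddings}

We first construct a profile for $U_0$, and then a profile for $V_k$ that ends at its initial height. The two are joined by a degree argument.

\subsection{Crossings}
Let $\Gamma_1,\Gamma_2$ be parametrized plane curves. An \emph{essential crossing} is an isolated zero of $(s_1,s_2)\mapsto\Gamma_1(s_1)-\Gamma_2(s_2)$ with non-zero local degree. A local diffeomorphism of the plane multiplies this difference by a continuous invertible matrix. Essential crossings are therefore preserved by coordinate changes and by Poincar\'e maps between transverse sections.

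\begin{lemma}\label{lemma:crossing}
Suppose that $\Gamma_1,\Gamma_2$ are injective and analytic, and that $\Gamma_1-\Gamma_2$ has no zero on the boundary of a compact rectangle and has non-zero degree on it. Then the curves have an essential crossing.
\end{lemma}
\begin{proof}
It suffices to show that the zero set is finite. It is a compact analytic set on which $s_1$ is injective, so its dimension is at most one. If it is infinite, choose a non-isolated point with the largest value of $s_1$. A real analytic curve has an even number of half-branches at each point~\cite{Su}, so there are at least two here. Both project onto intervals to the left of this value, which contradicts injectivity.
\end{proof}

\subsection{A profile joining the focal submanifolds}
In this subsection, $\ve=0$ and $z_2=0$, and we write $z=z_1$. The weight is $w=pq(p^2-q^2)^{n-2}$, on the lune $\{0<q<p\}\subset\bS^2$. We call $\{q=0\}$ the first wall and $\{p=q\}$ the second.

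\begin{proposition}\label{prop:outer}
There are $h_1,h_2\in(0,1)$ such that the shot $\gamma$ from the first wall at height $z=h_1$ ends on the second wall at height $-h_2$, with $z'<0$ in between. On any section of the zero energy level transverse to $\gamma$, the shots from the first wall and the reversed shots from the second wall have an essential crossing at $\gamma$.
\end{proposition}
\begin{proof}
Write $(p,q,z)=(\sin r\cos\theta,\sin r\sin\theta,\cos r)$ with $0<\theta<\frac\pi4$. Then $2w=v(\theta)\sin^{m-1}r$, where $v=\sin2\theta\cos^{n-2}2\theta$. The function $\log v$ is strictly concave. At its maximum point $\theta_*$, we have $(\log v)_{\theta\theta}=-4(m-1)$. Let $\alpha$ be the angle between a trajectory and $\partial_r$, and let $d\sigma=ds/\sin r$. Equation~\eqref{eqn:arc} becomes
\begin{equation}\label{eqn:polar}
r_\sigma=\sin r\cos\alpha,\qquad\theta_\sigma=\sin\alpha,\qquad\alpha_\sigma=-m\cos r\sin\alpha+(\log v)_\theta\cos\alpha .
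\end{equation}
The quantity $I:=v(\theta)\cos\alpha$ satisfies $I_\sigma=m\,v\cos r\sin^2\alpha$.

Consider a shot from either wall at height $h\in(0,1)$. Since $(wz')'=-mwz$, the function $wz'$ is negative and decreasing while $z>0$. After an initial segment, $w$ and $-z'$ are therefore bounded below. The shot reaches $z=0$ transversally inside the lune, and $|\alpha|<\frac\pi2$ along the way. We stop it there. It never passes through $(\theta,\alpha)=(\theta_*,0)$, because the meridian $\{\theta=\theta_*\}$ is a trajectory.

\smallskip\noindent\textbf{Step 1: small heights.}
As $h\downarrow0$, the shot converges to the equator. The quotient $z/h$ converges to the regular solution of $(vf_\theta)_\theta=-mvf$ that equals $1$ on the initial wall. This function has a simple zero before the opposite wall. Otherwise $f$ would decrease at a rate at least $c/v$, and $1/v$ is not integrable at that wall. Hence, for small $h$, the stopped shot meets the meridian at most once, and its final value of $I$ tends to $0$.

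\smallskip\noindent\textbf{Step 2: large heights.}
Fix $r_1<\frac\pi2$. We claim that $I\to v(\theta_*)$ at $r=r_1$ as $h\uparrow1$. If not, then $I\leq v(\theta_*)-c$ up to $r=r_1$ along a sequence of shots, while the elapsed time $\sigma$ tends to infinity. As in~\eqref{eqn:convex}, we have $(\theta^2)_{\sigma\sigma}\geq1$ near $\theta=0$, and similarly near $\frac\pi4$. For a small $c_1>0$, each unit time interval thus contains a state in the compact set
\[
\{0\leq r\leq r_1,\quad c_1\leq\theta\leq\tfrac\pi4-c_1,\quad|\alpha|\leq\tfrac\pi2,\quad I\leq v(\theta_*)-c\}.
\]
No solution of~\eqref{eqn:polar} starting in this set has $\alpha\equiv0$. By compactness, $I$ gains a definite amount in the next $c_1/2$ units of time. This contradicts the boundedness of $I$ and proves the claim.

By monotonicity of $I$, we get $(\theta,\alpha)\to(\theta_*,0)$ locally uniformly for $r\in(0,\frac\pi2]$. Divide $(\theta-\theta_*,\alpha)$ by its norm at $r=\frac\pi2$. Along a subsequence, the first component converges to a non-zero solution of the linearized equation. In the variable $X=\cot r$, this equation is
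\[
(1+X^2)(Pu_X)_X+4(m-1)Pu=0,\qquad P:=(1+X^2)^{-\frac{m-1}2},
\]
which is the large-height limit equation of~\cite{FT} for $g=4$. The polynomial $f=X^3-\frac{3}{m-4}X$ solves the same equation with the smaller constant $3(m-3)$ in place of $4(m-1)$. Let $X_1$ be its positive zero. By Sturm comparison, $u$ vanishes in $(0,X_1)$.

Suppose that $u$ has no zero in $(X_1,\infty)$, say $u>0$ there. Then $P(f_Xu-fu_X)$ is non-negative at $X_1$ and strictly increasing, so $(u/f)_X\leq-cX^{m-7}$ for large $X$. As $m\geq7$, this contradicts $u>0$. Thus $u$ has two simple zeros in $(0,\infty)$. For $h$ near $1$, the shot therefore crosses the meridian at least twice before it is stopped.

\smallskip\noindent\textbf{Step 3: winding.}
Along shots from the first wall, let $\psi_1$ be the polar angle of $(\theta_*-\theta,\alpha)$. Along shots from the second, let $\psi_2$ be the polar angle of $(\theta-\theta_*,-\alpha)$. Both angles start in $(0,\frac\pi2)$. By~\eqref{eqn:polar}, they pass the values $\frac\pi2+j\pi$ only upwards, and they do so exactly at the crossings of the meridian. The final values thus satisfy $\psi_i<\frac{3\pi}2$ for small $h$, and $\psi_i>\frac{3\pi}2$ for $h$ near $1$.

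The function $I$ and the polar angle of $(\theta_*-\theta,\alpha)$ are analytic coordinates on the universal cover of $(0,\frac\pi4)\times(-\frac\pi2,\frac\pi2)\setminus\{(\theta_*,0)\}$. Reflecting a shot in $\{z=0\}$ and reversing it changes $\alpha$ to $-\alpha$. The shots from the first wall and the reflected, reversed shots from the second are therefore represented by
\[
\Gamma_1(h)=(I_1(h),\psi_1(h)),\qquad\Gamma_2(h)=(I_2(h),3\pi-\psi_2(h)).
\]
These curves are analytic, and they are injective by uniqueness for~\eqref{eqn:polar}.

Choose levels $I_-$ close to $0$ and $I_+$ close to $v(\theta_*)$. Choose intervals $[a_i,b_i]$ with $I_i(a_i)=I_-$, $I_i(b_i)=I_+$, and $I_-<I_i<I_+$ in between. On the boundary of their product, the first component of $\Gamma_1-\Gamma_2$ vanishes only at $(a_1,a_2)$ and $(b_1,b_2)$, and it has opposite signs on the two remaining arcs. The second component $\psi_1+\psi_2-3\pi$ is negative at the first corner and positive at the second. The degree is $\pm1$, and Lemma~\ref{lemma:crossing} completes the proof.
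\end{proof}

\subsection{A profile with vanishing Wronskian}
We next study the trajectories of $V_k$ on $\{q=0,\ p>0\}$, with time $\tau=\ve t$. In this subsection, dots and the Wronskian refer to $\tau$. Let $Y(\tau;\kappa)$ be the $z$-coordinate of the solution~\eqref{eqn:pole} with $u(0)=(1,\kappa,0)$, where now $\varrho=e^{\tau/k}$. It does not depend on $d$. Let $J_Y$ be its Wronskian.

\begin{proposition}\label{prop:inner}
Fix $h\in(0,1)$. For all sufficiently large $k$, the map
\[
(\kappa,\tau)\longmapsto\bigl(|Y(\tau;\kappa)|-h,\ J_Y(\tau;\kappa)\bigr)
\]
has an isolated zero $(\kappa_*,\tau_*)$ of non-zero local degree at which $Y_1Y_2\neq0$.
\end{proposition}
\begin{proof}
We construct a trajectory that follows the positive $z_1$-axis, leaves it along a Clifford arc, and then follows the negative $z_1$-axis to the height $h$.

\smallskip\noindent\textbf{Step 1: the Clifford arc.}
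For $V_\infty$, a polar graph $z=\sin\beta(\phi)\,(\cos\phi,\sin\phi)$ has weighted length
\[
\int\cos^N\!\beta\,\sin\beta\,\sin\phi\,\sqrt{\sin^2\beta+\beta_\phi^2}\;d\phi .
\]
The half-circle $|z|=c_*:=\sqrt{2/m}$ is critical, and its Jacobi equation is $f_{\phi\phi}+\cot\phi\,f_\phi+4f=0$. Since $4$ is not an eigenvalue of the unit $2$-sphere, reflection in $\phi=\frac\pi2$ shows that the solution regular at $\phi=0$ has $f(\frac\pi2)\neq0$ and $f_\phi(\frac\pi2)\neq0$.

For $c$ near $c_*$, let $\Gamma(c)$ be the value of $(z_2,\dot z_2)$ when the shot from $z=(c,0)$ reaches $z_1=0$. A bar will denote a change of sign in the second component, which corresponds to reflecting $z_1$ and reversing time. Both components of $\frac{d\Gamma}{dc}(c_*)$ are non-zero. Hence, for a small $\eta>0$, the map
\begin{equation}\label{eqn:clifford}
(c,\tilde c)\longmapsto\Gamma(c)-\bar\Gamma(\tilde c)
\end{equation}
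has exactly one zero in $[c_*-\eta,c_*+\eta]^2$, at the center, and it has degree $\pm1$.

Fix $L$ with $\max\{h,c_*+2\eta\}<L<1$. We next choose $\delta>0$ small, and finally $k$ large. The shot from $(c,0)$ first meets $\{z_2=\delta\}$ at $z_1=e_\infty(c)$, where $e_\infty$ is $C^1$-close to the identity on $[c_*-2\eta,c_*+2\eta]$. Set $e_\pm:=e_\infty(c_*\pm\eta)$.

\smallskip\noindent\textbf{Step 2: two families in a strip.}
Consider two families of trajectories of $V_k$ in $R:=\{z_1>0,\ 0<z_2<\delta\}$:
\begin{enumerate}[(A)]
\item the trajectories $Y(\cdot\,;\kappa)$ with $\kappa>0$;
\item the trajectories starting at $z=h(\cos\phi,\sin\phi)\in R$ with $\dot z$ pointing radially outwards.
\end{enumerate}
In $R$, equations~\eqref{eqn:star} and~\eqref{eqn:J} give
\begin{equation}\label{eqn:strip}
\ddot z_2=p^{2N}\bigl(1-m(z_2^2+k^{-2}z_1^2)\bigr)z_2\geq\tfrac12p^{2N}z_2,\qquad\dot J=(1-k^{-2})p^{2N}z_1z_2>0.
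\end{equation}
Thus $\dot z_2>0$ and $J>0$ after the start, and each trajectory leaves $R$ in finite time. It does so transversally, because $J>0$ forces $\dot z_1<0$ on $\{z_1=0\}$. The value $e$ of $z_1$ at the exit, and the maximum $M$ of $z_1$ up to the exit, are therefore continuous in the parameter.

We claim that there is a constant $C=C(n,L)$ with the following property:
\begin{equation}\label{eqn:turn}
\text{if $\dot z_1=0$ and $z_1=a\leq L$ at some time before the exit, then $|e-a|\leq C\delta$.}
\end{equation}
Let $\ell$ be the arclength measured from that time, and let $p_0^2=(1-L^2)/2$. Initially $V_k=\dot z_2^2(1+z_2^2/p^2)\leq2\dot z_2^2$. As long as $p\geq p_0$, integrating~\eqref{eqn:strip} gives $\dot z_2^2\geq\frac12p_0^{2N}(z_2^2+a^2/k^2)$. The speed is at most $z_2+(a+\ell)/k$. With $C:=4p_0^{-N}$, it follows that
\[
\frac{d\ell}{dz_2}\leq\frac C2\Bigl(1+\frac{\ell}{kz_2}\Bigr).
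\]
For $k>C$, this preserves the inequality $\ell<Cz_2$. For small $\delta$, that inequality in turn preserves $p>p_0$, which proves~\eqref{eqn:turn}.

As the parameter tends to zero, both families follow the $z_1$-axis towards $z_1=1$, so $M\to1$. In family (A), we have $M\to0$ as $\kappa\to\infty$, since a time translation changes the initial data to $(\kappa^{-1/k},1,0)$. In family (B), we have $M<L$ when the starting point is close to $\{z_2=\delta\}$. Each family therefore has a smallest parameter with $M=L$. At this parameter, \eqref{eqn:turn} gives $e\geq L-C\delta>e_+$.

In family (A), we have $e<e_-$ for large $\kappa$. In family (B), let $\phi\downarrow0$ with $k$ fixed. The trajectories then pass arbitrarily close to $(p,z)=(0,1,0)$. This is a wall point of $V_k$, and its shot is the $z_1$-axis. By Lemma~\ref{lemma:wall}(ii), the trajectories return along the axis, and they reach $\{z_1<e_-/2\}$ inside $R$ with $\dot z_1<0$. By~\eqref{eqn:turn}, they have $e\leq e_-/2+C\delta<e_-$.

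In each family, we can thus choose a compact parameter interval that $e$ maps into $[e_-,e_+]$, with the two endpoints mapped to $e_-$ and $e_+$. In family (B), we choose it below the smallest parameter with $M=L$. Every chosen trajectory has length at least $\min\{e_-,L-e_+\}>4\delta$ before its exit.

\smallskip\noindent\textbf{Step 3: the limit $k\to\infty$.}
We claim that the exit state of a chosen trajectory differs from that of the $V_\infty$-shot from $(e_\infty^{-1}(e),0)$ by an amount that tends to zero uniformly as $k\to\infty$.

Take any sequence of chosen trajectories with $k_j\to\infty$, parametrized on $(-T_j,0]$ with exit time $0$ and $T_j\leq\infty$. Along a subsequence, $T_j\to T\in[0,\infty]$, and the trajectories converge locally smoothly to a trajectory of $V_\infty$. On $(-T,0]$, the limit has $0<z_2\leq\delta$ with $z_2$ non-decreasing. By~\eqref{eqn:convex}, its length there is at most $3\delta$. If $T$ were finite, the lengths would converge, contradicting the lower bound $4\delta$. Hence $T=\infty$. As $\tau\to-\infty$, the limit converges to a zero of $V_\infty$ within distance $3\delta$ of the exit point. This is a wall point, so the limit is a shot by Lemma~\ref{lemma:wall}(i). The claim follows.

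\smallskip\noindent\textbf{Step 4: matching.}
For large $k$, the chosen trajectories thus stay in the open quadrant $\{z_1,z_2>0\}$ until they reach $\{z_1=0\}$ transversally. Their states there define analytic curves $\Gamma_A(\kappa)$ and $\Gamma_B(\phi)$. The first is injective because $\kappa=\lim_{\tau\to-\infty}z_2/z_1^k$. The second is injective because $J$ increases strictly in the quadrant and vanishes at the starting point.

By Step 3, the map $\Gamma_A-\bar\Gamma_B$ is uniformly close to the composition of~\eqref{eqn:clifford} with a product of two interval maps of degree $\pm1$. It therefore has degree $\pm1$, and Lemma~\ref{lemma:crossing} gives an essential crossing $(\kappa_*,\phi_*)$. The trajectory $Y(\cdot\,;\kappa_*)$ continues as a reflected, reversed member of family (B). At some time $\tau_*$, it reaches $h(-\cos\phi_*,\sin\phi_*)$ with $J=0$ and $\dot J\neq0$.

Near this state, $\{J=0\}$ is a transverse section with coordinates $(|z|,\arg z)$. On it, the reflected family (B) is the curve $\phi\mapsto(h,\pi-\phi)$. Since the crossing is essential, the restriction of $|Y|-h$ to $\{J_Y=0\}$ has an isolated zero at $\kappa_*$ and changes sign there. Together with $\partial_\tau J_Y\neq0$, this proves the proposition.
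\end{proof}

\subsection{Joining the profiles}
Fix $\gamma,h_1,h_2$ as in Proposition~\ref{prop:outer}. Apply Proposition~\ref{prop:inner} with $h=h_1$ to obtain $k$ and $(\kappa_*,\tau_*)$, and fix a compact neighborhood $K$ of this point. Dots refer to $t$ again, and $\delta$ denotes a new small constant.

\begin{lemma}\label{lemma:leave}
There are $c,C>0$ such that, for all small $\delta>0$, all small $\ve\geq0$, and all $(\kappa,\tau)\in K$, the potential $U_\ve$ has a trajectory on $(-\infty,0]$ with
\[
q(0)=\delta,\qquad q,\dot q>0,\qquad q(t)+|z(t)-Y(\tau+\ve t;\kappa)|\leq C\delta e^{ct}.
\]
Its state at $t=0$ is continuous in $(\kappa,\tau,\ve)$. For $\ve=0$, it is the shot from the point $q=0$, $z=Y(\tau;\kappa)$. Uniformly on $K$, we have
\begin{equation}\label{eqn:J-inner}
J(0)=\ve J_Y(\tau;\kappa)+O(\ve^2).
\end{equation}
\end{lemma}
\begin{proof}
Let $\bar z(t)=Y(\tau+\ve t;\kappa)$ and $\bar p=\sqrt{1-|\bar z|^2}$. These define a zero energy solution of~\eqref{eqn:star} with $q=0$ and $|\dot{\bar z}|\leq C\ve$. By compactness, there is $c>0$ with $\bar p^{N}\geq2c$ for all $t\leq0$ and all parameters. Setting $z=\bar z+\chi$, equation~\eqref{eqn:star} becomes
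\[
\ddot q-\bar p^{2N}q=R_1,\qquad\ddot\chi=R_2 .
\]
The term $R_1$ is $q$ times a smooth function that vanishes when $(q,\dot q,\chi,\dot z,\ve)=0$. The right-hand side of the equation for $z$ vanishes to second order at $(q,\dot q,\dot z,\ve)=0$, for every $z$. Hence $R_1$ and $R_2$ vanish at $(q,\dot q,\chi,\dot\chi)=0$, and they have Lipschitz constant $O(\delta+\ve)$ where these variables are $O(\delta)$.

We work in the norm $\sup_{t\leq0}e^{-ct}(|q|+|\dot q|+|\chi|+|\dot\chi|)$. The linear problem
\[
\ddot q-\bar p^{2N}q=f_1,\qquad q(0)=\delta,\qquad\ddot\chi=f_2
\]
has a unique solution of finite norm, and this norm is at most $C(\delta+\sup e^{-ct}|f|)$. For $q$, this follows from the maximum principle with the barrier $e^{ct}$. For $\chi$, we integrate twice from $-\infty$. The contraction principle now gives a unique solution of the nonlinear problem in a ball of radius $O(\delta)$. Uniqueness and the Arzel\`a--Ascoli theorem give continuous dependence on the parameters in $C^1_{\rm loc}$.

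The energy is zero, as we see by letting $t\to-\infty$. Moreover, $\ddot q=Bq$ with $B>0$, so $q$ and $\dot q$ are positive. The statement for $\ve=0$ follows from Lemma~\ref{lemma:wall}(i). Finally, the right-hand sides of~\eqref{eqn:J} for this solution and for $\bar z$ differ by $O(\ve^2e^{ct})$. Integrating over $(-\infty,0]$ proves~\eqref{eqn:J-inner}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:brieskorn}]
Identify $z$ with $z_1+iz_2$. On $K$, we have $|Y(\tau+\tau';\kappa)|\geq c_1e^{\tau'/k}$ for all $\tau'\leq0$ and some $c_1>0$. Fix $\delta$ so small that Lemma~\ref{lemma:leave} holds with $C\delta<c_1$. We also require that $\gamma$ meets $\{q=\delta\}$ exactly once, almost orthogonally and at positive height. Near this state and its rotations in $z$, the four functions
\[
|z|,\qquad\tfrac{d}{dt}|z|,\qquad\arg z,\qquad J
\]
are coordinates on the section $\{q=\delta\}$ of the zero energy level, for all small $\ve$.

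\smallskip\noindent\textbf{Step 1: existence.}
Let $\beta_*=\arg Y(\tau_*;\kappa_*)$. For $(h,\beta)$ near $(h_2,\beta_*)$, take the $U_\ve$-shot from the point of $\{p=q\}$ with $z=-he^{i\beta}$. Follow it until it reaches $\{q=\delta\}$, and reverse it. For $\ve=0$, this is a planar shot rotated by $\beta$. Since $J$ vanishes at the wall, \eqref{eqn:J} gives
\begin{equation}\label{eqn:J-outer}
J(s)=-\ve^2(1-k^{-2})\int_s^{s_{\rm end}}\mu\,z_1z_2\,ds,\qquad\mu:=\frac{(p^2-q^2)^{2n-4}(p^2+q^2)}{\sqrt{U_\ve}} .
\end{equation}
The function $\mu$ is bounded on $\{\delta\leq q\leq p\}$ and positive off the wall. In particular, $J=O(\ve^2)$ on this arc.

Let $F_\ve(\kappa,\tau,h,\beta)\in\bR^4$ be the difference between the section coordinates of the trajectory in Lemma~\ref{lemma:leave} and those of the reversed shot, with the last entry divided by $\ve$. By~\eqref{eqn:J-inner} and~\eqref{eqn:J-outer}, the maps $F_\ve$ converge uniformly near $(\kappa_*,\tau_*,h_2,\beta_*)$ to
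\[
F_0=\bigl(\mathcal D(|Y|,h),\ \arg Y-\beta,\ J_Y\bigr).
\]
Here $\mathcal D(\tilde h,h)\in\bR^2$ is the difference of the planar shots with heights $\tilde h$ and $-h$. By Proposition~\ref{prop:outer}, it has an isolated zero of non-zero degree at $(h_1,h_2)$. The map $F_0$ is the composition of $\mathcal D\times\mathrm{id}_{\bR^2}$ with
\[
(\kappa,\tau,h,\beta)\longmapsto(|Y|,\ h,\ \arg Y-\beta,\ J_Y),
\]
which has non-zero local degree by Proposition~\ref{prop:inner}. Thus $F_0$ has an isolated zero of non-zero degree. For small $\ve$, the maps $F_\ve$ have zeros converging to it.

Taking $\ve=k/d$ with $d$ large, we obtain a trajectory $\gamma_d$ in $\{0<q<p\}$ from $o$ to the wall $\{p=q\}$. Its part in $\{q\geq\delta\}$ converges smoothly, up to the wall, to the corresponding part of $\gamma$ rotated by $\beta_*$.

\smallskip\noindent\textbf{Step 2: smoothness.}
Assume that $1/d<c$. The estimate in Lemma~\ref{lemma:leave} gives $e^{-t/d}z_1\to e^{\tau/k}\neq0$ as $t\to-\infty$. Lemmas~\ref{lemma:pole} and~\ref{lemma:wall} then show that $\gamma_d$ is admissible. By Propositions~\ref{prop:reduction} and~\ref{prop:topology}, it generates a smooth immersion of $\Sigma_d$. This immersion is minimal on a dense set, and hence everywhere. The part in $\{q\geq\delta\}$ has volume at least a fixed positive multiple of $d$.

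\smallskip\noindent\textbf{Step 3: embeddedness.}
On the first part of $\gamma_d$, the function $q$ increases strictly from $0$ to $\delta$. The rest lies in $\{q>\delta\}$ and is $C^1$-close to a simple regular arc. Hence $\gamma_d$ is simple.

It remains to show that $z\neq0$. On the first part, $|z|\geq c_1e^{t/d}-C\delta e^{ct}>0$. Near the final wall, $|z|$ is close to $h_2>0$. On the rest of the curve we use~\eqref{eqn:J-outer}. If $z_\gamma$ denotes the height function of $\gamma$, then
\[
\ve^{-2}J(s)\longrightarrow-(1-k^{-2})\sin\beta_*\cos\beta_*\int_s^{s_{\rm end}}\mu\,z_\gamma^2\,ds
\]
uniformly. We have $\sin\beta_*\cos\beta_*\neq0$ by Proposition~\ref{prop:inner}, so the limit is bounded away from zero outside any neighborhood of the final wall. For large $d$, it follows that $J\neq0$ there, and therefore $z\neq0$. Proposition~\ref{prop:topology} shows that the immersion is an embedding.
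\end{proof}

\section{Self-intersections in codimension two}

We finish by comparing an equivariant minimal immersion with the level sets of $|\zeta|^2/|Z\cdot Z|$.

\begin{proof}[Proof of Theorem~\ref{thm:obstruction}]
Suppose that $(Z,\zeta,u)$ is an equivariant minimal embedding of $\Sigma_d$, and let
\[
f:=\log\frac{2|\zeta|^2}{|Z\cdot Z|}.
\]
We denote the two singular orbits of $\Sigma_d$ by $M_1$ and $M_2$. The $d$-th roots of unity act freely on $\Sigma_d\setminus M_1$, but they fix every ambient point with $\zeta=0$. Hence $\zeta\neq0$ off $M_1$.

At points fixed by $\mathrm O(n-2)$, write $Z=P\xi_0+Q\bar\xi_0$, so that $Z\cdot Z=2PQ$. The isotropy circle of $\xi_0\in M_1$ rotates the normal disk. Relative to this rotation, it acts on $P,Q,\zeta,u$ with weights $0,d,1,0$. At distance $s$ from $M_1$ we thus have $Q=O(s^d)$, and $|\zeta|\geq cs$ because the map is an immersion. Therefore $f\to+\infty$ at $M_1$. On $M_2$, equivariance makes $Z$ a complex multiple of a real vector, and $Z\neq0$ because this orbit is immersed. So $f$ is finite on $M_2$. Consequently, $f$ attains a finite minimum, and it is smooth near a minimum point.

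Consider a curve orthogonal to the orbits and fixed by $\mathrm O(n-2)$. The Killing field that rotates $\zeta$ commutes with $G$. By minimality, its flux through each principal orbit is zero, so it is orthogonal to the curve. Together with the two circles of $\bS^1\times\mathrm{SO}(2)\subset G$, it generates all phase rotations of $(P,Q,\zeta)$. These phases are therefore constant where $PQ\zeta\neq0$. As in Proposition~\ref{prop:reduction}, the curve $(p,q,z,u):=(|P|,|Q|,|\zeta|,u)$ is a trajectory of
\[
U=\Theta\cdot(p^2q^2+e\rho^2z^2),\qquad\Theta:=(p^2-q^2)^{2n-4},\quad\rho^2:=p^2+q^2,\quad e:=d^{-2}.
\]
Put $a=\dot p/p$, $b=\dot q/q$ and $c=\dot z/z$. Since $f=2\log z-\log p-\log q$, equation~\eqref{eqn:star} gives
\[
\dot f=2c-a-b,\qquad\ddot f=\Theta\,(2e\rho^2-\rho^2-2ez^2)+a^2+b^2-2c^2 .
\]
If $\dot f=0$, then $a^2+b^2-2c^2=\frac12(a-b)^2$, and the energy relation gives $p^2a^2+q^2b^2+\frac14z^2(a+b)^2\leq U$. Maximizing $(a-b)^2$ under this constraint yields $\ddot f\leq\Theta B(e)$, where
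\[
B(e):=2e\rho^2-\rho^2-2ez^2+\frac{\rho^2+z^2}{2}\cdot\frac{p^2q^2+e\rho^2z^2}{p^2q^2+\frac14\rho^2z^2}.
\]
The function $B$ is affine in $e$, with $B(\frac14)=0$. Moreover, $B(0)\leq-\frac12\rho^2$, because $p^2q^2\leq\frac14\rho^4$. Hence $B(e)\leq-\frac12(1-4e)\rho^2<0$ for $d\geq3$.

Near the minimum point, $p$, $q$ and $z$ are bounded away from zero. For general $\dot f$, the same computation therefore holds there with an error $O(\sqrt U\,|\dot f|)$. The induced Laplacian is $\Delta f=\ddot f/U$, so we obtain
\[
\Delta f\leq-c_0+C|\nabla f|,\qquad c_0>0,
\]
on the nearby principal orbits. By continuity, this also holds if the minimum point lies on $M_2$. At a minimum point, $\nabla f=0$ and $\Delta f\geq0$, which is a contradiction.
\end{proof}

\end{document}
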